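\documentclass[12pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\iO}{\int_\Omega}
\newcommand{\dt}{\partial_t}
\newcommand{\dn}{\partial_{\boldsymbol n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
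\renewcommand{\phi}{\varphi}
\newcommand{\step}[1]{\par\medskip\noindent{\bf #1.}\quad}

\begin{document}

\title{Exponential mixing for a Cahn--Hilliard system with logarithmic potential and finite-dimensional localized noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider the Cahn--Hilliard equation with logarithmic potential in a smooth bounded domain of dimension $d=2$ or $d=3$, driven by a mass-conserving additive white noise. We prove that $d+1$ Brownian motions, acting with arbitrarily small intensity in an arbitrarily small ball, are enough to make the dynamics exponentially mixing: for each value of the mass there is exactly one invariant measure, and it attracts the law of every solution at a uniform exponential rate. The same holds if the noise acts on a finite number of eigenfunctions that depends only on the domain. The proof treats the Brownian path as a control. When the order parameter is strictly separated from the pure phases, the control-to-state operator is differentiable, and we show through the adjoint system that its derivative almost surely has dense range. Separation is needed only for a short time and with positive probability, which is why three dimensions can be included.

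\vskip3mm
\noindent{\bf Keywords:} Stochastic Cahn--Hilliard equation, logarithmic potential, strict separation, localized noise, hypoellipticity, exponential mixing.

\vskip3mm
\noindent{\bf AMS (MOS) Subject Classification:} 60H15, 37A25, 35K55, 35B60, 93B05.
\end{abstract}

\section{Introduction}

Throughout, $\Omega$ is a smooth bounded domain in $\R^d$, $d\in\{2,3\}$, with boundary $\Gamma$ and outer normal derivative $\dn$. Given independent standard Brownian motions $B_1,\dots,B_N$ and functions $g_1,\dots,g_N$ on $\Omega$ with zero mean, our \emph{state system} is
\begin{alignat}{2}
& d\phi-\Delta\mu\,dt=\sum_{i=1}^N g_i\,dB_i &\quad&\text{in }\Omega\times(0,\infty),\label{s1}\\
& \mu=-\Delta\phi+F'(\phi) &&\text{in }\Omega\times(0,\infty),\label{s2}\\
& \dn\phi=\dn\mu=0 &&\text{on }\Gamma\times(0,\infty),\label{s3}\\
& \phi(0)=\phi_0 &&\text{in }\Omega,\label{s4}
\end{alignat}
where $F$ is the \emph{logarithmic potential}
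\begin{equation}\label{Flog}
F(r):=(1+r)\ln(1+r)+(1-r)\ln(1-r)-c_1r^2,\qquad |r|\le1 .
\end{equation}
We are concerned with the following question.
\begin{quote}
{\bf (M)}\quad Does the law of $\phi(t)$ converge as $t\to\infty$ to a limit that depends on $\phi_0$ only through its mean value, and if so, how fast?
\end{quote}

The system describes phase separation in a binary mixture. The order parameter $\phi$ equals $\pm1$ in the pure phases, $\mu$ is the chemical potential, and random forcing was introduced in the model by Cook \cite{Cook}. For large $c_1$ the unforced system has many unstable directions and may have many equilibria with the same mass. A positive answer to {\bf (M)} therefore has to come from the noise. We are interested in the case in which the noise has very few components and vanishes outside a small part of $\Omega$.

For polynomial potentials and nondegenerate noise, invariant measures were studied by Da Prato and Debussche \cite{DPD}. For the potential \eqref{Flog}, the closest results that we know are one-dimensional. Debussche and Gouden\`ege \cite{DG} proved exponential mixing for conservative space-time white noise. Gouden\`ege and Manca \cite{GM} proved uniqueness of the invariant measure for a degenerate noise that acts directly on sufficiently many low modes, their number depending on the instability of the potential.

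When the unstable directions are not forced directly, the basic theory is that of Hairer and Mattingly \cite{HM06,HM11}. It is designed for polynomial nonlinearities and rests on a H\"ormander condition. If the $g_i$ are supported in a small ball, then so are all the Lie brackets, and this condition fails. Localized or highly degenerate \emph{bounded} noises were treated by control methods by Shirikyan \cite{Shi} and by Kuksin, Nersesyan and Shirikyan \cite{KNS}. Recently, Liu, Xiang and Zhang \cite{LXZ} proved exponential mixing for the Allen--Cahn equation with localized white noise. These works concern regular nonlinearities. To our knowledge, {\bf (M)} has remained open for the logarithmic potential whenever the noise is localized or misses some unstable modes.

We show that the answer is positive, with an exponential rate, under two conditions on $g=(g_1,\dots,g_N)$ that involve neither $c_1$, nor the mass, nor the intensity of the noise. They are met by $d+1$ explicit functions supported in any given ball, and by finitely many eigenfunctions of the Laplacian.

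Our starting point is the method by which Colli, Gilardi, Signori and Sprekels \cite{CGSS} derive optimality conditions for a nonisothermal Cahn--Hilliard system. If $\phi$ is \emph{strictly separated} from $\pm1$, then $F$ behaves like a smooth function, the control-to-state operator is Fr\'echet differentiable, and its derivative can be analyzed by means of an adjoint system. We apply this with the Brownian path as the control. The difficulty is that separation is not available. It is the reason why \cite{CGSS} treats \eqref{Flog} only for $d=2$, and for additive white noise we do not know it even in that case. The proof rests on three observations.

First, two solutions driven by the same path diverge at most at a deterministic exponential rate. As a consequence, if distances are measured with a small H\"older exponent, it is enough to differentiate the control-to-state operator on a short time interval and on an event of small positive probability. On such an event, separation can be proved. Second, the roughness of the path forces an adjoint state that annihilates the range of the derivative to satisfy infinitely many moment identities. Because the derivatives of $F$ are sums of two poles, these identities imply that the adjoint state vanishes on an open set, and unique continuation does the rest. Third, a strong constant source saturates the mixture and erases the initial datum.

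Several ideas are borrowed. Compensating a change of the initial datum by a shift of the noise is the strategy of \cite{HM06,Shi}, and the role of a derivative with dense range was identified in \cite{KNS}. The pathwise use of roughness follows \cite{MP,FS}. The final contraction argument is a form of the weak Harris theorem \cite{HMS}, and the $L^1$ estimate in Section~3 is of the type used for Skorokhod problems \cite{Cepa}.

Section~2 contains the assumptions and the statements. In Section~3 we construct the control-to-state operator and prove the separation results. Section~4 deals with the linearized and adjoint systems, and Section~5 with problem {\bf (M)}.

\section{Notation, assumptions and main results}

We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, drop the index if $p=2$, and put
\[
H:=L^2(\Omega),\qquad V:=H^1(\Omega),\qquad W:=\{v\in H^2(\Omega):\dn v=0\text{ on }\Gamma\}.
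\]
The operator $A:=-\Delta$ has domain $W$. The mean value of $v\in V^*$ is $\overline v$, and $V_0$, $V_0^*$ are the subspaces of $V$, $V^*$ on which it vanishes. Let $\cN:V_0^*\to V_0$ be the inverse of the Neumann Laplacian. Then $(v,z)_*:=\langle v,\cN z\rangle$ is an inner product on $V_0^*$, with norm $\|\cdot\|_*$. Our hypotheses are the following.

\begin{itemize}
\item[\bf(A1)] $F$ is given by \eqref{Flog} with $c_1>0$, and $m\in(-1,1)$. We write $F'(r)=\beta(r)-\kappa r$, with $\beta(r):=\ln\frac{1+r}{1-r}$ and $\kappa:=2c_1$.
\item[\bf(A2)] $g_i\in D(A^2)$ and $\overline{g_i}=0$ for $i=1,\dots,N$.
\item[\bf(A3)] There is a nonempty open set $\omega\subset\Omega$ on which $g\ne0$ and such that, if $g(y)=s\,g(x)$ with $x\in\omega$, $y\in\Omega$ and $s\ne0$, then $y=x$.
\item[\bf(A4)] For some $b\in\R^N$, all level sets of $\Theta:=\cN(b\cdot g)$ have measure zero.
\end{itemize}
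Conditions {\bf(A3)} and {\bf(A4)} persist if further components are added to $g$. The phase space is
\[
\cX:=\{v\in L^\infty(\Omega):|v|\le1,\ \overline v=m\},
\]
with the distance $\|v_1-v_2\|_*$. It is compact, since $H$ is compactly embedded in $V^*$. Smoothing by the Neumann heat semigroup shows that $\cX\cap V$ is dense in $\cX$, also for the norm of $H$. For $T>0$ we set $Q_T:=\Omega\times(0,T)$ and
\[
\cU_T:=\{w\in C^0([0,T];\R^N):w(0)=0\},\qquad \cH_T:=\cU_T\cap H^1(0,T;\R^N),
\]
with the norms $\|w\|_\infty$ and $\|h\|_{\cH}:=\|h'\|_{L^2(0,T)}$.

Let $\phi_0\in\cX$ and $w\in\cU_T$. We call $\phi$ a \emph{solution} for $(\phi_0,w)$ if $\phi(0)=\phi_0$, $|\phi|<1$ a.e.\ in $Q_T$,
\[
\phi-g\cdot w\in H^1(0,T;V^*)\cap L^2(0,T;W),\qquad \mu:=-\Delta\phi+F'(\phi)\in L^2(0,T;V),
\]
and, a.e.\ in $(0,T)$,
\begin{equation}\label{weak}
\langle\dt(\phi-g\cdot w),z\rangle+\iO\nabla\mu\cdot\nabla z=0\qquad\text{for all }z\in V .
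\end{equation}
It is classical that a solution exists if $\phi_0\in\cX\cap V$ and $w\in\cH_T$, see \cite{KNP,AW}. Our first result extends the control-to-state operator to all continuous paths.

\begin{theorem}[Well-posedness of the state system]\label{T:wp}
Assume {\bf(A1)}--{\bf(A2)}. There is a unique continuous map $\cS:\cX\times\cU_T\to C^0([0,T];\cX)$ such that $\cS(\phi_0,w)=\phi$ whenever $\phi$ is a solution for $(\phi_0,w)$. Its value $\cS_t(v,w)$ at time $t$ depends only on $v$ and $w|_{[0,t]}$. With $\Lambda:=\kappa^2/2$ and a locally bounded function $K$ on $\cU_T$, we have
\begin{align}
&\cS_{s+t}(v,w)=\cS_t\big(\cS_s(v,w),w(s+\cdot)-w(s)\big),\label{cocycle}\\
&\|\cS_t(v_1,w)-\cS_t(v_2,w)\|_*\le e^{\Lambda t}\|v_1-v_2\|_*,\label{lip}\\
&\|\cS(v,w)\|_{L^2(0,T;W)}\le K(w).\label{L2W}
\end{align}
\end{theorem}

The solution process of \eqref{s1}--\eqref{s4} is $\phi(t):=\cS_t(\phi_0,B)$, where $B=(B_1,\dots,B_N)$. By \eqref{cocycle}, $P_tf(v):=\E f(\cS_t(v,B))$ defines a Feller semigroup on $\cX$.

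\begin{remark}
The process is thus the limit of the solutions driven by any smooth uniform approximation of $B$. By estimate \eqref{L1} below, it satisfies \eqref{s1}--\eqref{s2} in the sense of distributions with $\beta(\phi)$ replaced by a locally finite measure. This leaves room for a reflection at $\pm1$, as in \cite{DG}. We neither need nor claim that reflection is absent.
\end{remark}

\begin{theorem}[Exponential mixing]\label{T:mix}
Assume {\bf(A1)}--{\bf(A4)}. Then $(P_t)$ has exactly one invariant probability measure $\nu$, and $\nu(\cX\cap W)=1$. Moreover, there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
\Big|P_tf(\phi_0)-\int_{\cX}f\,d\nu\Big|\le Ce^{-\gamma t}\Lip(f)
\end{equation}
for all $\phi_0\in\cX$, all $t\ge0$ and all Lipschitz continuous $f:\cX\to\R$.
\end{theorem}

\begin{corollary}\label{C:ex}
Assume {\bf(A1)}, and let the $\sigma_i$ be arbitrary nonzero numbers. The conclusions of Theorem~\ref{T:mix} hold in each of the following cases.
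\begin{itemize}
\item[\rm(i)] $D=\{|x-x^0|<\rho\}$ is any ball with $\overline D\subset\Omega$, the function $\zeta\in C^\infty(\R^d)$ is radial about $x^0$, positive in $D$ and zero elsewhere, $N=d+1$, and
\[
g_i=\sigma_i\,\zeta(x)(x_i-x_i^0)\quad(1\le i\le d),\qquad g_{d+1}=\sigma_{d+1}\,\zeta(x)\big(c-|x-x^0|^2\big),
\]
where $c$ is determined by $\overline{g_{d+1}}=0$.
\item[\rm(ii)] $g_i=\sigma_i\psi_i$, where $\psi_1,\psi_2,\dots$ is an orthonormal basis of zero-mean eigenfunctions of $A$, and $N\ge N_0$. Here $N_0$ is independent of $c_1$, $m$ and the $\sigma_i$.
\end{itemize}
\end{corollary}

We close the section with some standard tools. We have
\begin{alignat}{2}
&\|v\|^2\le\|v\|_*\|\nabla v\|&\quad&\text{for }v\in V_0,\label{interp}\\
&\|v\|_\infty\le\eps\|v\|_W+C_\eps\|v\|_*&&\text{for }v\in W\cap V_0\text{ and }\eps>0,\label{ehr}\\
&\|Ae^{-tA^2}\|_{\mathcal L(H,V)}+\|Ae^{-tA^2}\|_{\mathcal L(V,W)}\le Ct^{-3/4}&&\text{for }0<t\le1.\label{semi}
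\end{alignat}
As $d\le3$, composition with a smooth function maps bounded subsets of $W$ to bounded subsets of $W$, and multiplication by an element of $W$ is a bounded operator on $H$, $V$ and $W$. Next, let $y\in C^0([t_0,t_1];H)$ be a mild solution of $\dt y+A^2y=f$ with $f\in L^\infty(t_0,t_1;H)$. Then, for every $t>t_0$,
\begin{equation}\label{reg}
y\in H^1(t,t_1;H)\cap L^2(t,t_1;D(A^2))\cap C^{3/4}([t,t_1];H)\cap L^\infty(t,t_1;C^2(\overline\Omega)).
\end{equation}
This follows from the spectral theorem and Duhamel's formula, using $D(A^{15/8})\subset C^2(\overline\Omega)$ for the last property. If $y(t_0)\in W$, then the first two properties hold for $t=t_0$ as well, and $y\in C^0([t_0,t_1];W)$.

The letter $C$ stands for constants that may change at each occurrence. They depend on the data in {\bf(A1)}--{\bf(A4)} and on quantities fixed in the statement being proved. Further dependences are shown by subscripts.

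\section{Continuous dependence and separation results}

\begin{proof}[Proof of Theorem~\ref{T:wp}]
Let $\phi$ be a solution for $(\phi_0,w)$ and put $G:=g\cdot w$. Testing \eqref{weak} by $1$ gives $\overline\phi=m$. Below, $K(w)$ denotes various locally bounded functions of $w$ that do not depend on $\phi_0$.

\step{First estimate}
Let $\rho:=(1-|m|)/3$. Choose a partition $(t_k)$ of $[0,T]$ such that $\|G(t)-G(t_k)\|_\infty<\rho$ on $[t_k,t_{k+1}]$. The same partition works for all nearby paths. On $[t_k,t_{k+1}]$, the function $v:=m+G-G(t_k)$ satisfies $|v|\le1-2\rho$, and
\[
\beta(r)(r-s)\ge\rho|\beta(r)|-C\qquad\text{for }|r|<1,\ |s|\le1-2\rho .
\]
Hence, testing \eqref{weak} by $\cN(\phi-v)$, we find
\[
\frac12\frac d{dt}\|\phi-v\|_*^2+\rho\|\beta(\phi)\|_1\le\frac14\|\nabla v\|^2+C .
\]
Since $|\phi-v|\le2$, integration and summation over $k$ yield
\begin{equation}\label{L1}
\|\beta(\phi)\|_{L^1(Q_T)}\le K(w).
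\end{equation}

\step{Second estimate}
We test \eqref{weak} by $\phi-G$. Recalling that $\iO\beta(\phi)\Delta\phi\le0$ and that $\Delta g_i\in L^\infty(\Omega)$, we obtain
\[
\frac d{dt}\|\phi-G\|^2+\|\Delta\phi\|^2\le C\big(1+|w|^2+|w|\,\|\beta(\phi)\|_1\big).
\]
In view of \eqref{L1}, this gives $\|\phi\|_{L^2(0,T;W)}\le K(w)$.

\step{Third estimate}
Let $\phi_1,\phi_2$ be solutions with paths $w_1,w_2$. Put $y:=\phi_1-\phi_2$ and $z:=y-g\cdot(w_1-w_2)$, and test the difference of the equations by $\cN z$. By the monotonicity of $\beta$,
\[
\frac12\frac d{dt}\|z\|_*^2+\|\nabla y\|^2\le\kappa\|y\|^2+\iO(\mu_1-\mu_2)\,g\cdot(w_1-w_2).
\]
In the last integral we move the Laplacian onto $g$. With \eqref{interp}, this leads to
\begin{equation}\label{diff}
\frac d{dt}\|z\|_*^2+\|\nabla y\|^2\le2\Lambda\|y\|_*^2+C|w_1-w_2|\big(1+\|\beta(\phi_1)\|_1+\|\beta(\phi_2)\|_1\big).
\end{equation}
For $w_1=w_2$ we get \eqref{lip}. In general, if $\|w_1-w_2\|_\infty\le1$, Gronwall's lemma and \eqref{L1} give
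\[
\sup_{[0,T]}\|y\|_*^2\le C\|y(0)\|_*^2+C\big(1+K(w_1)+K(w_2)\big)\|w_1-w_2\|_\infty .
\]
So the solution map is uniformly continuous near each point of $\cX\times\cU_T$, and its domain contains the dense set $(\cX\cap V)\times\cH_T$. It therefore has a unique continuous extension. All stated properties pass to the limit, \eqref{L2W} by weak lower semicontinuity.
\end{proof}

For $R>0$ and $\eta\in(0,1)$, we introduce the compact set of separated states
\[
\cK(R,\eta):=\{v\in\cX\cap W:\ \|v\|_W\le R,\ \|v\|_\infty\le1-\eta\}.
\]
The next lemma says that a solution with regular initial datum remains separated as long as it is close to this set in the weak distance of $\cX$.

\begin{lemma}[Persistence of separation]\label{L:pers}
Given $R$ and $\eta$, there are $R',\delta>0$ with the following property. Let $\tau\in(0,1]$, let $\phi_0\in\cX\cap W$ with $\|\phi_0\|_W\le R$, and let $w\in\cU_\tau$ with $\|w\|_\infty\le1$. Suppose that $\phi:=\cS(\phi_0,w)$ satisfies $\operatorname{dist}(\phi(t),\cK(R,\eta))\le\delta$ for all $t\in[0,\tau]$. Then $\phi$ is a solution for $(\phi_0,w)$, we have $\phi(t)\in\cK(R',\eta/2)$ for all $t\in[0,\tau]$, and
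\begin{equation}\label{phireg}
\phi-g\cdot w\in C^{3/4}([t,\tau];H),\qquad \phi\in L^\infty(t,\tau;C^2(\overline\Omega))\qquad\text{for every }t>0 .
\end{equation}
\end{lemma}

\begin{proof}
Take $f\in C_c^\infty(\R)$ with $f=F'$ on $[-1+\eta/2,1-\eta/2]$, and put $G:=g\cdot w$. By the contraction principle, the problem
\[
\dt y+A^2y=-A\big(f(y+G)+AG\big),\qquad y(0)=\phi_0,
\]
has a mild solution $y\in C^0([0,\tau];H)$. Duhamel's formula and \eqref{semi} bound $y$ first in $V$ and then in $W$. Thus $\widetilde\phi:=y+G$ satisfies $\|\widetilde\phi(t)\|_W\le R'$ on $[0,\tau]$, where $R'\ge R$ depends only on $R$ and $\eta$. The right-hand side of the equation then lies in $L^\infty(0,\tau;H)$, so that \eqref{reg} applies and $\widetilde\phi$ is continuous on $\overline{Q_\tau}$.

By \eqref{ehr}, we can choose $\delta$ so that $\|v\|_W\le2R'$ and $\|v\|_*\le\delta$ imply $\|v\|_\infty\le\eta/4$. In particular, $\|\phi_0\|_\infty\le1-3\eta/4$. Let $t^*\in(0,\tau]$ be the largest time such that $|\widetilde\phi|\le1-\eta/2$ on $Q_{t^*}$. On $[0,t^*]$, the function $\widetilde\phi$ is a solution of the original problem and hence equals $\phi$. Our choice of $\delta$ then gives $|\widetilde\phi|\le1-3\eta/4$ on $Q_{t^*}$. Therefore $t^*=\tau$.
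\end{proof}

\begin{proposition}[Separation with positive probability]\label{P:sep}
There are a set $\cK=\cK(R,\eta)$ and numbers $p_0,\delta_0>0$ such that, whenever $v_1,v_2\in\cX$ and $\|v_1-v_2\|_*\le\delta_0$, there is a deterministic time $t\in(0,1)$ with
\[
\PP\big(\cS_t(v_1,B)\in\cK\text{ and }\cS_t(v_2,B)\in\cK\big)\ge p_0 .
\]
\end{proposition}

\begin{proof}
Fix $v_0\in\cX$ and let $\widehat\phi:=\cS(v_0,0)$. We first recall why $\widehat\phi$ is separated at almost all times (cf.\ \cite{MZ}). By \eqref{L2W}, $\widehat\phi(t)\in W$ for a.e.\ $t$, so $\widehat\phi$ is a solution after every positive time, and $\dt\widehat\phi\in L^2_{loc}(0,\infty;V^*)$. Applying \eqref{diff} to $\widehat\phi(\cdot+s)$ and $\widehat\phi$, dividing by $s^2$ and letting $s\to0$, we get $\dt\widehat\phi\in L^2_{loc}(0,\infty;V)$. Hence, by elliptic regularity, there is $t_1\in(0,1)$ at which \eqref{s2} holds and both $\widehat\phi$ and $\widehat\mu$ belong to $W\subset L^\infty(\Omega)$. Choose $r\in(0,1)$ with $\beta(r)>\|\widehat\mu(t_1)\|_\infty+\kappa$. Testing \eqref{s2} by $(\widehat\phi-r)^+$ and by $(-\widehat\phi-r)^+$ gives $|\widehat\phi(t_1)|\le r$. By continuity and Lemma~\ref{L:pers}, there are $t_2\in(t_1,1)$, $R_1$ and $\eta_1$ such that $\widehat\phi(t)\in\cK(R_1,\eta_1)$ on $[t_1,t_2]$.

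Now let $\phi:=\cS(v,w)$, with $(v,w)$ in a neighborhood of $(v_0,0)$ in $\cX\times\cU_1$. By \eqref{L2W}, there is $R_2\ge R_1$, independent of $(v,w)$, such that $\|\phi(t')\|_W\le R_2$ for some $t'\in(t_1,t_2)$. Let $R',\delta$ be associated with $R_2,\eta_1$ by Lemma~\ref{L:pers}. We shrink the neighborhood so that $\|w\|_\infty\le1/2$ and $\|\phi-\widehat\phi\|_*\le\delta$ on $[0,1]$. The lemma, applied on $[t',t_2]$, gives $\phi(t_2)\in\cK(R',\eta_1/2)$.

Thus every $v_0$ has an open neighborhood that is mapped at a fixed time into a fixed set of separated states, for all paths in a ball around $0$. Such a ball has positive Wiener measure. We cover $\cX$ by finitely many of these neighborhoods, take a set $\cK$ containing the corresponding sets, and let $\delta_0$ be smaller than a Lebesgue number of the cover.
\end{proof}

\section{The linearized and adjoint systems}

From now on, $\cK$ is the set given by Proposition~\ref{P:sep}. Since $\cS$ is continuous and $\cX$ is compact, we can fix $\tau,r\in(0,1]$ such that Lemma~\ref{L:pers} applies to all data in $\cK\times\cO$, where
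\[
\cO:=\{w\in\cU_\tau:\|w\|_\infty<r\}.
\]
These solutions are uniformly separated and uniformly bounded in $W$. By \eqref{ehr}, the map $\cS$ is continuous from $\cK\times\cO$ to $C^0(\overline{Q_\tau})$.

\subsection{Differentiability of the solution operator}

For $a\in L^\infty(Q_\tau)$, $\xi_0\in V_0^*$ and $h\in\cH_\tau$, consider the linear problem
\begin{equation}\label{lin}
\frac d{dt}(\xi,z)_*+\iO\nabla\xi\cdot\nabla z+\iO a\,\xi z=(g\cdot h',z)_*\quad\text{for all }z\in V_0,\qquad \xi(0)=\xi_0 .
\end{equation}
It is the weak form of $\dt\xi+A(A\xi+a\xi)=g\cdot h'$. By \eqref{interp} and Lions' theorem, it has a unique solution $\xi\in C^0([0,\tau];V_0^*)\cap L^2(0,\tau;V_0)$. We write
\[
\xi(\tau)=J_a\xi_0+L_ah .
\]
Let $\|a\|_\infty,\|\widetilde a\|_\infty\le M$. Taking $z=\xi$ bounds $\xi$ in the above space by $C_M(\|\xi_0\|_*+\|h\|_\cH)$. The same test for the difference of two solutions gives
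\begin{equation}\label{opdiff}
\|J_a-J_{\widetilde a}\|_{\mathcal L(V_0^*)}+\|L_a-L_{\widetilde a}\|_{\mathcal L(\cH_\tau,V_0^*)}\le C_M\|a-\widetilde a\|_\infty .
\end{equation}
If $h=0$, the energy estimate in $H$ reads $\frac d{dt}\|\xi\|^2+\|\Delta\xi\|^2\le M^2\|\xi\|^2$. Multiplying it by $t$, we see that $\xi\in C^0((0,\tau];H)$ and $\|\xi(\tau)\|\le C_M\|\xi_0\|_*$. Hence $J_a$ is compact.

The following is the analogue, in our setting, of the differentiability theorem of \cite{CGSS}.

\begin{theorem}[Differentiability of the solution operator]\label{T:diff}
Let $(v_0,w_0)\in\cK\times\cO$ and $a:=F''(\cS(v_0,w_0))$. For every $\eps>0$ there is $\rho>0$ such that
\[
\|\cS_\tau(v_2,w+h)-\cS_\tau(v_1,w)-J_a(v_2-v_1)-L_ah\|_*\le\eps\big(\|v_2-v_1\|_*+\|h\|_\cH\big)
\]
whenever $v_1,v_2\in\cK$ and $\|v_1-v_0\|_*$, $\|v_2-v_0\|_*$, $\|w-w_0\|_\infty$, $\|h\|_\cH$ are less than $\rho$.
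\end{theorem}

\begin{proof}
For small $\rho$, both $w$ and $w+h$ lie in $\cO$. Put $\phi_1:=\cS(v_1,w)$ and $\phi_2:=\cS(v_2,w+h)$. Then $\phi_2-\phi_1$ solves \eqref{lin} with $\xi_0=v_2-v_1$ and with the coefficient
\[
\widetilde a:=\int_0^1F''\big(\phi_1+s(\phi_2-\phi_1)\big)\,ds .
\]
By uniform separation and the continuity of $\cS$ into $C^0(\overline{Q_\tau})$, we have $\|\widetilde a-a\|_\infty\to0$ uniformly as $\rho\to0$. The claim follows from \eqref{opdiff}.
\end{proof}

\subsection{A unique continuation result}

Results of the following kind are known for fourth-order parabolic operators, see \cite{SS,GK}. We include a proof of the version that we need.

\begin{lemma}\label{L:uc}
Let $I$ be a bounded open interval, and let $q\in H^1(I;H)\cap L^2(I;H^4(\Omega))$ satisfy
\[
|\dt q-\Delta^2q|\le C\big(|q|+|\nabla q|+|\Delta q|\big)\qquad\text{a.e.\ in }\Omega\times I .
\]
If $q=0$ in $\omega\times I$, then $q=0$ in $\Omega\times I$.
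\end{lemma}

\begin{proof}
Let $\omega_1$ be a ball with $\overline{\omega_1}\subset\omega$. By a lemma of Fursikov and Imanuvilov (see \cite[Lemma~2.68]{Cor}), there is $\varrho\in C^\infty(\overline\Omega)$ with $\varrho>0$ in $\Omega$, $\varrho=0$ on $\Gamma$, and $\nabla\varrho\ne0$ in $\overline\Omega\setminus\omega_1$. Put $\Omega_1:=\Omega\setminus\overline{\omega_1}$ and $\ell:=se^{\lambda\varrho}$, where $s\ge\lambda\ge1$. In this proof, a bar denotes complex conjugation.

\step{First estimate}
We claim that $\lambda$ can be fixed so that
\begin{equation}\label{car2}
s^3\|e^\ell y\|^2\le C\|e^\ell(\Delta+z)y\|^2
\end{equation}
for all $s\ge\lambda$, all $z\in\mathbb C$ with $\Re z\le|\Im z|$, and all complex $y\in H^2(\Omega)$ with compact support in $\Omega_1$. Until $\lambda$ is fixed, constants are independent of $s$, $\lambda$ and $z$. With $v:=e^\ell y$, we have $e^\ell(\Delta+z)y=Sv+Tv$, where
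\[
Sv:=\Delta v+(|\nabla\ell|^2+\Re z)v,\qquad Tv:=i(\Im z)v-2\nabla\ell\cdot\nabla v-(\Delta\ell)v .
\]
Integration by parts gives
\[
\Re\iO Sv\,\overline{Tv}=2\iO D^2\ell(\nabla v,\nabla\overline v)+2\iO D^2\ell(\nabla\ell,\nabla\ell)|v|^2+\Re\iO\overline v\,\nabla\Delta\ell\cdot\nabla v .
\]
Set
\[
X:=\lambda^4\iO\ell^3|v|^2,\qquad Y:=\lambda^2\iO\ell\,|\nabla\varrho\cdot\nabla v|^2,\qquad Z:=\lambda\iO\ell\,|\nabla v|^2,
\]
and $E:=\|Sv\|^2+\|Tv\|^2+X+Y$. We have $\nabla\ell=\lambda\ell\nabla\varrho$, $D^2\ell=\lambda^2\ell\,\nabla\varrho\otimes\nabla\varrho+\lambda\ell D^2\varrho$, $|\nabla\Delta\ell|\le C\lambda^3\ell$ and $\ell\ge\lambda$. Hence, for some $c>0$,
\[
\|Sv+Tv\|^2\ge cE-CZ-C\lambda^{-1}X .
\]
To bound $Z$, we multiply $Sv$ by $\lambda\ell\overline v$ and obtain
\[
Z=-\lambda\Re\iO\ell\,\overline v\,Sv-\lambda^2\Re\iO\ell\,\overline v\,\nabla\varrho\cdot\nabla v+\lambda\iO\ell\,(|\nabla\ell|^2+\Re z)|v|^2 .
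\]
By the definition of $T$,
\[
(\Re z)|v|\le|\Im z||v|\le|Tv|+2\lambda\ell\,|\nabla\varrho\cdot\nabla v|+C\lambda^2\ell|v| .
\]
Moreover, $\|\lambda\ell v\|\le\lambda^{-1}X^{1/2}$ and $\lambda^2\iO\ell^2|v||\nabla\varrho\cdot\nabla v|\le\lambda^{-1}(XY)^{1/2}$. It follows that $Z\le C\lambda^{-1}E$. Fixing $\lambda$ large, we arrive at \eqref{car2}.

\step{Second estimate}
Let $\sigma\in\R$ and $z^2=i\sigma$. Then \eqref{car2} applies to both $z$ and $-z$, and $\Delta^2-i\sigma=(\Delta\mp z)(\Delta\pm z)$. For $y\in H^4(\Omega)$ with compact support in $\Omega_1$, we deduce
\[
s^6\|e^\ell y\|^2+s^3\|e^\ell(\Delta+z)y\|^2+s^3\|e^\ell(\Delta-z)y\|^2\le C\|e^\ell(\Delta^2-i\sigma)y\|^2 .
\]
The left-hand side controls $s^3\|e^\ell\Delta y\|^2$. It also controls $s^3\|e^\ell\nabla y\|^2$, since an integration by parts gives $\|e^\ell\nabla y\|^2\le\|e^\ell\Delta y\|^2+Cs^2\|e^\ell y\|^2$. By Plancherel's theorem in the time variable,
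\begin{equation}\label{car4}
\iint e^{2\ell}\big(s^6|u|^2+s^3|\nabla u|^2+s^3|\Delta u|^2\big)\le C\iint e^{2\ell}|\dt u-\Delta^2u|^2
\end{equation}
for all $u\in H^1(I;H)\cap L^2(I;H^4(\Omega))$ with compact support in $\Omega_1\times I$.

\step{Conclusion}
Let $t_0\in I$ and $\eps>0$. Take $\zeta\in C_c^\infty(\Omega)$ equal to $1$ on $\{\varrho\ge\eps\}$ and $\chi\in C_c^\infty(I)$ equal to $1$ near $t_0$. Choose $k$ so large that $\Phi:=e^{\lambda\varrho}-k(t-t_0)^2$ is negative wherever $\chi\ne1$. The function $u:=\zeta\chi q$ has compact support in $\Omega_1\times I$, and
\[
|\dt u-\Delta^2u|\le C\big(|u|+|\nabla u|+|\Delta u|\big)+f,
\]
where $f\in L^2(\Omega\times I)$ vanishes on $\{\Phi>e^{\lambda\eps}\}$. We apply \eqref{car4} to $e^{-sk(t-t_0)^2}u$. Differentiating the exponential adds a term of size $Cs|u|$. For large $s$, all terms except $f$ are absorbed, and
\[
\iint e^{2s\Phi}|u|^2\le C\exp(2se^{\lambda\eps})\iint|f|^2 .
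\]
Letting $s\to\infty$ gives $u=0$ on $\{\Phi>e^{\lambda\eps}\}$. Thus $q(t_0)=0$ on $\{\varrho>\eps\}$, and $\eps$, $t_0$ were arbitrary.
\end{proof}

\subsection{The adjoint system and the range of the derivative}

Let $e_1,\dots,e_N$ be the standard basis of $\R^N$. We call $w\in\cU_\tau$ \emph{rough} if, for every rational $t\in(0,\tau)$ and every $i$, there is a sequence $s_j\searrow0$ with
\begin{equation}\label{rough}
s_j^{-1/2}\big(w(t+s_j)-w(t)\big)\to e_i .
\end{equation}
Brownian paths are almost surely rough. Indeed, for fixed $t$, $i$ and $k$, the events $\{|2^{j/2}(B(t+2^{-j})-B(t))-e_i|<1/k\}$ all have the same positive probability. So infinitely many of them occur with positive probability, which equals one by Blumenthal's law.

\begin{theorem}[Density of the range]\label{T:dense}
Assume {\bf(A1)}--{\bf(A3)}. Let $v\in\cK$, let $w\in\cO$ be rough, and put $\phi:=\cS(v,w)$ and $a:=F''(\phi)$. Then the range of $L_a$ is dense in $V_0^*$.
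\end{theorem}

\begin{proof}
Let $q_\tau\in V_0^*$ be orthogonal to the range, and let $q$ solve the adjoint system
\begin{equation}\label{adj}
-\frac d{dt}(q,z)_*+\iO\nabla q\cdot\nabla z+\iO a\,qz=0\quad\text{for all }z\in V_0,\qquad q(\tau)=q_\tau .
\end{equation}
Up to time reversal, this is \eqref{lin} with $h=0$. In particular, $q\in C^0([0,\tau);H)$. Since $a$ is bounded in $W$, Duhamel's formula and \eqref{semi} show that $q$ is locally bounded on $[0,\tau)$, first in $V$ and then in $W$. Hence $A(aq)$ is locally bounded in $H$, and $q$ has the regularity \eqref{reg} on compact subintervals of $[0,\tau)$.

\step{First step: duality}
Testing \eqref{lin} by $q$ and \eqref{adj} by $\xi$, we get
\[
0=(L_ah,q_\tau)_*=\sum_{i=1}^N\int_0^\tau h_i'(t)\,(g_i,q(t))_*\,dt\qquad\text{for all }h\in\cH_\tau .
\]
So $(g_i,q)_*$ vanishes identically. The choice $z=g_i$ in \eqref{adj} now gives
\begin{equation}\label{first}
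\iO q\,\big(\beta'(\phi)g_i-\kappa g_i-\Delta g_i\big)=0\qquad\text{on }(0,\tau).
\end{equation}

\step{Second step: differentiation along the noise}
Let $f\in C^\infty(-1,1)$ and $k,k_0\in L^\infty(\Omega)$, and suppose that $\iO q\,(f(\phi)k+k_0)=0$ on $(0,\tau)$. We claim that
\[
\iO q\,f'(\phi)\,k\,g_i=0\qquad\text{on }(0,\tau),\quad i=1,\dots,N .
\]
Let $t$ be rational and let $s_j$ be as in \eqref{rough}. Both $q$ and $\phi-g\cdot w$ are $3/4$-H\"older continuous in $H$ near $t$, by \eqref{reg} and \eqref{phireg}. Therefore
\[
\frac{q(t+s_j)-q(t)}{s_j^{1/2}}\to0,\qquad\frac{\phi(t+s_j)-\phi(t)}{s_j^{1/2}}\to g_i\qquad\text{in }H .
\]
Since $\phi$ is continuous and separated, the corresponding quotient of $f(\phi)$ tends to $f'(\phi(t))g_i$ in $H$. We subtract the assumed identities at the times $t+s_j$ and $t$, divide by $s_j^{1/2}$, and let $j\to\infty$. This proves the claim at rational times, and at all times by continuity.

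Starting from \eqref{first}, we obtain by induction that
\begin{equation}\label{moments}
\iO q\,\beta^{(|\alpha|)}(\phi)\,g^\alpha=0\qquad\text{on }(0,\tau)
\end{equation}
for every multi-index $\alpha\in\mathbb N_0^N$ with $|\alpha|\ge2$.

\step{Third step: vanishing in $\omega$}
Fix $t\in(0,\tau)$. For $k\ge1$, we have
\[
\beta^{(k)}(r)=(k-1)!\,\Big[\Big(\frac1{1-r}\Big)^k-\Big(\frac{-1}{1+r}\Big)^k\Big].
\]
Thus \eqref{moments} says that
\begin{equation}\label{push}
\iO q\,P\Big(\frac g{1-\phi}\Big)=\iO q\,P\Big(\frac{-g}{1+\phi}\Big)
\end{equation}
for every polynomial $P$ on $\R^N$ without constant and linear terms. These polynomials form an algebra that separates points and has the origin as its only common zero. The two arguments of $P$ in \eqref{push} are bounded. By the Stone--Weierstrass theorem, \eqref{push} holds for all continuous $P$ with $P(0)=0$. Hence the images of the signed measure $q\,dx$ under these two maps coincide on $\R^N\setminus\{0\}$.

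Let $E\subset\omega$ be compact, and consider the Borel set $\mathcal C:=\{s\,g(x):x\in E,\ s>0\}$, which does not contain $0$. By {\bf(A3)}, the preimage of $\mathcal C$ under $g/(1-\phi)$ is $E$, while its preimage under $-g/(1+\phi)$ is empty. So $\int_Eq=0$. As $E$ and $t$ are arbitrary, $q=0$ in $\omega\times(0,\tau)$.

\step{Conclusion}
We have $\dt q-\Delta^2q=-\Delta(aq)$, and $a$ is locally bounded in $C^2(\overline\Omega)$ on $(0,\tau]$ by \eqref{phireg}. Lemma~\ref{L:uc} applies on every interval whose closure lies in $(0,\tau)$. Thus $q=0$, and $q_\tau=0$ by continuity in $V_0^*$.
\end{proof}

\begin{corollary}\label{C:squeeze}
Let $v_0\in\cK$, let $w_0\in\cO$ be rough, and let $\eps>0$. There are $\Xi\in\mathcal L(V_0^*,\cH_\tau)$ and $\rho>0$ such that
\[
\big\|\cS_\tau\big(v_2,w+\Xi(v_2-v_1)\big)-\cS_\tau(v_1,w)\big\|_*\le\eps\|v_2-v_1\|_*
\]
whenever $v_1,v_2\in\cK$ and $\|v_1-v_0\|_*$, $\|v_2-v_0\|_*$, $\|w-w_0\|_\infty$ are less than $\rho$.
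\end{corollary}

\begin{proof}
Let $a:=F''(\cS(v_0,w_0))$. Since $J_a$ is compact and $L_a$ has dense range, there is an orthogonal projection $\Pi$ onto a finite-dimensional subspace of this range with $\|(I-\Pi)J_a\|\le\eps/2$. Composing $-\Pi J_a$ with a linear right inverse of $L_a$ on this subspace, we obtain $\Xi$ with $\|J_a+L_a\Xi\|\le\eps/2$. Now apply Theorem~\ref{T:diff} with $\eps/(2+2\|\Xi\|)$ in place of $\eps$, and divide the resulting $\rho$ by $1+2\|\Xi\|$.
\end{proof}

\section{The mixing problem}

For $f:\cX\to\R$ and $\alpha\in(0,1)$, let $[f]_\alpha$ be the $\alpha$-H\"older seminorm and $\osc f:=\sup f-\inf f$. By \eqref{lip},
\begin{equation}\label{holder}
[P_tf]_\alpha\le e^{\alpha\Lambda t}[f]_\alpha,\qquad \osc P_tf\le\osc f .
\end{equation}

\subsection{Nearby initial data}

\begin{proposition}\label{P:near}
Assume {\bf(A1)}--{\bf(A3)}. There are $\alpha,\vartheta\in(0,1)$ and $\delta_1,C_1>0$ such that
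\[
|P_2f(v_1)-P_2f(v_2)|\le\vartheta\,[f]_\alpha\|v_1-v_2\|_*^\alpha+C_1\osc f\,\|v_1-v_2\|_*
\]
for all $\alpha$-H\"older continuous $f$ and all $v_1,v_2\in\cX$ with $\|v_1-v_2\|_*\le\delta_1$.
\end{proposition}

\begin{proof}
Put $p:=\frac12\PP(B|_{[0,\tau]}\in\cO)>0$. For the moment, $\alpha,\eps\in(0,1)$ are arbitrary.

\step{First step: separated data}
We claim that there are $\delta_\eps,C_\eps>0$ such that, for $v_1,v_2\in\cK$ with $\|v_1-v_2\|_*\le\delta_\eps$,
\begin{equation}\label{stepone}
|P_\tau f(v_1)-P_\tau f(v_2)|\le e^{\alpha\Lambda\tau}(1-p+p\eps^\alpha)[f]_\alpha\|v_1-v_2\|_*^\alpha+C_\eps\osc f\,\|v_1-v_2\|_* .
\end{equation}
As $\cK$ is compact, it suffices to prove this for $v_1,v_2$ in a neighborhood of a given $v_0\in\cK$.

Corollary~\ref{C:squeeze} assigns an operator and a radius to each rough path in $\cO$. The open balls with half these radii cover almost all of $\cO$. Since $\cU_\tau$ is separable, finitely many of them have a union $U$ of Wiener measure at least $p$. Denote their centers by $w_j$, and the associated operators and radii by $\Xi_j$ and $\rho_j$, where $1\le j\le n$. Choose Lipschitz functions $\chi_j:\cU_\tau\to[0,1]$ such that $\chi_j(w)=0$ if $\|w-w_j\|_\infty\ge\rho_j$, and such that $\chi_0:=1-\sum_{j\ge1}\chi_j$ is nonnegative and vanishes on $U$. Then $\E\chi_0(B)\le1-p$.

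Let $\|v_k-v_0\|_*<\min_j\rho_j$ for $k=1,2$, and put $h_j:=\Xi_j(v_2-v_1)$ and $f_k(w):=f(\cS_\tau(v_k,w))$. Subtracting a constant, we may assume that $\sup|f|\le\osc f$. The Cameron--Martin formula and Pinsker's inequality give
\[
|\E\Psi(B+h)-\E\Psi(B)|\le\sup|\Psi|\;\|h\|_\cH
\]
for $h\in\cH_\tau$ and bounded measurable $\Psi$. Taking $\Psi=\chi_jf_2$ and using the Lipschitz continuity of $\chi_j$, we infer that
\[
\big|\E[\chi_j(B)f_2(B)]-\E[\chi_j(B)f_2(B+h_j)]\big|\le C_\eps\osc f\,\|v_1-v_2\|_* .
\]
Consequently,
\begin{align*}
|P_\tau f(v_2)-P_\tau f(v_1)|\le{}&\sum_{j=1}^n\E\big[\chi_j(B)\,|f_2(B+h_j)-f_1(B)|\big]\\
&+\E\big[\chi_0(B)\,|f_2(B)-f_1(B)|\big]+C_\eps\osc f\,\|v_1-v_2\|_* .
\end{align*}
Where $\chi_j\ne0$, $j\ge1$, Corollary~\ref{C:squeeze} bounds the difference in the sum by $\eps^\alpha[f]_\alpha\|v_1-v_2\|_*^\alpha$. By \eqref{lip}, the difference multiplying $\chi_0$ is at most $e^{\alpha\Lambda\tau}[f]_\alpha\|v_1-v_2\|_*^\alpha$. This proves \eqref{stepone}.

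\step{Second step: general data}
Let $v_1,v_2\in\cX$ with $\|v_1-v_2\|_*\le\delta_1:=\min\{\delta_0,e^{-\Lambda}\delta_\eps\}$, and let $t$ be the time given by Proposition~\ref{P:sep}. With $\widetilde f:=P_{2-t-\tau}f$, we have
\[
P_2f(v_1)-P_2f(v_2)=\E\big[P_\tau\widetilde f(\cS_t(v_1,B))-P_\tau\widetilde f(\cS_t(v_2,B))\big].
\]
On an event of probability at least $p_0$, both arguments lie in $\cK$, and we use \eqref{stepone}. On its complement we use \eqref{holder}. Together with \eqref{lip}, this gives the assertion with
\[
\vartheta=e^{2\alpha\Lambda}\big(1-p_0p+p_0p\,\eps^\alpha\big).
\]
The numbers $p_0$ and $p$ depend on neither $\alpha$ nor $\eps$. We first choose $\alpha$ so that $e^{2\alpha\Lambda}(1-p_0p)<1$, and then $\eps$ so that $\vartheta<1$.
\end{proof}

\subsection{Distant initial data}

\begin{proposition}\label{P:far}
Assume {\bf(A1)}, {\bf(A2)} and {\bf(A4)}. For every $\delta>0$, the set $\cS_2(\cX,B)$ has diameter less than $\delta$ with positive probability.
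\end{proposition}

\begin{proof}
The diameter of $\cS_2(\cX,w)$ is a continuous function of $w$, and the Wiener measure has full support in $\cU_2$. It is thus enough to find one path for which the diameter is less than $\delta$. We take $w_k(t):=ktb$ with large $k>0$.

By {\bf(A4)}, there is $c\in\R$ such that $v^*:=\operatorname{sign}(\Theta-c)$ has mean value $m$. Let $\phi_0,v\in\cX\cap V$ and $\phi:=\cS(\phi_0,w_k)$. Testing \eqref{weak} by $\cN(\phi-v)$ gives
\[
\frac12\frac d{dt}\|\phi-v\|_*^2+\iO\mu(\phi-v)=k\iO\Theta(\phi-v).
\]
Since $\beta$ is the derivative of a bounded convex function on $(-1,1)$, we have $\iO\mu(\phi-v)\ge-\frac14\|\nabla v\|^2-C$. Moreover, $\iO\Theta(v^*-\phi)=\iO|\Theta-c|\,|v^*-\phi|$, because $v^*$ and $\phi$ have the same mean and $|\phi|\le1$. Hence
\[
\int_{Q_2}|\Theta-c|\,|v^*-\phi|\le2\iO\Theta(v^*-v)+\frac Ck\big(1+\|\nabla v\|^2\big).
\]
We choose $v$ close to $v^*$ in $H$ and then $k$ large. This shows that the left-hand side tends to zero as $k\to\infty$, uniformly in $\phi_0$. As $|\Theta-c|>0$ a.e.\ and $|v^*-\phi|\le2$, it follows that $\phi\to v^*$ in $L^2(Q_2)$, uniformly in $\phi_0$. For two such solutions, \eqref{cocycle} and \eqref{lip} yield
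\[
\|\phi_1(2)-\phi_2(2)\|_*\le\frac{e^{2\Lambda}}2\int_0^2\|\phi_1-\phi_2\|_*\,dt .
\]
By the density of $\cX\cap V$, the diameter of $\cS_2(\cX,w_k)$ tends to zero.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{T:mix}]
With the constants of Proposition~\ref{P:near}, fix $\delta\in(0,\delta_1]$ such that $\vartheta+C_1\delta<1$. Consider the metric
\[
\mathsf d(v_1,v_2):=\min\big\{1,\ \delta^{-\alpha}\|v_1-v_2\|_*^\alpha\big\},
\]
and let $f$ be $1$-Lipschitz with respect to $\mathsf d$. Then $[f]_\alpha\le\delta^{-\alpha}$ and $\osc f\le1$. If $\|v_1-v_2\|_*\le\delta$, then $\|v_1-v_2\|_*\le\delta\,\mathsf d(v_1,v_2)$, and Proposition~\ref{P:near} gives
\[
|P_2f(v_1)-P_2f(v_2)|\le(\vartheta+C_1\delta)\,\mathsf d(v_1,v_2).
\]
Otherwise $\mathsf d(v_1,v_2)=1$. By Proposition~\ref{P:far}, the $\mathsf d$-diameter of $\cS_2(\cX,B)$ is at most $1/2$ with some probability $p_1>0$, whence
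\[
|P_2f(v_1)-P_2f(v_2)|\le(1-p_1/2)\,\mathsf d(v_1,v_2).
\]
So $P_2$ contracts the Lipschitz seminorm associated with $\mathsf d$ by a factor $\theta<1$. Since $\cX$ is bounded, this seminorm is at most $C\Lip(f)$ for every Lipschitz continuous $f$. Therefore
\[
\osc P_tf\le C\,\theta^{\lfloor t/2\rfloor}\Lip(f).
\]
An invariant probability measure $\nu$ exists by the Krylov--Bogoliubov theorem, as $\cX$ is compact. For any such measure, the left-hand side of \eqref{mix} is at most $\osc P_tf$. This proves \eqref{mix}, and uniqueness follows. Finally, by \eqref{L2W} the stationary process lies in $W$ for a.e.\ $t$, almost surely. Thus $\nu(\cX\cap W)=1$ by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:ex}]
Condition {\bf(A2)} is clear in both cases. The other two conditions do not depend on the $\sigma_i$, so we take $\sigma_i=1$.

\step{Case (i)}
We may assume $x^0=0$. Note that $0<c<\rho^2$, and put $\omega:=\{|x|<c/\rho\}\subset D$. Then $g\ne0$ on $\omega$. If $x\in\omega$ and $g(y)$ is a nonzero multiple of $g(x)$, then $y\in D$ and
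\[
(y,\,c-|y|^2)=s\,(x,\,c-|x|^2)
\]
for some $s\ne0$. Eliminating $y$, we find $(1-s)(c+s|x|^2)=0$. If the second factor vanished, we would have $|y|=c/|x|>\rho$. Hence $s=1$ and $y=x$, which is {\bf(A3)}.

Let $\Theta:=\cN g_1$. On each level set of $\Theta$ we have $g_1=-\Delta\Theta=0$ a.e., so the level set meets $D$ in a null set. In the connected set $\Omega\setminus\overline D$, the function $\Theta$ is harmonic. It is not constant there, since otherwise Green's formula would give $\int_Dg_1x_1=0$. By analyticity, {\bf(A4)} follows.

\step{Case (ii)}
Condition {\bf(A4)} holds because $\cN\psi_1$ is analytic and nonconstant in $\Omega$. Let $\omega$ be a ball with $\overline\omega\subset\Omega$. The span of the $\psi_i$ is dense in $Z:=D(A^2)\cap V_0$, which embeds in $C^1(\overline\Omega)$. So it contains a function $\psi$ with $\psi\ge1$ on $\overline\omega$, and $g\ne0$ on $\omega$ for large $N$.

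If {\bf(A3)} failed for all large $N$, there would be $x_N\in\omega$, $y_N\ne x_N$ and $s_N$ with $\psi_i(y_N)=s_N\psi_i(x_N)$ for $i\le N$. The numbers $s_N=\psi(y_N)/\psi(x_N)$ are bounded. Along a subsequence, $(x_N,y_N,s_N)\to(x,y,s)$, and $v(y)=s\,v(x)$ for all $v\in Z$. This forces $y=x$ and $s=1$. Now divide the identity
\[
(1-s_N)\psi_i(x_N)+\psi_i(y_N)-\psi_i(x_N)=0
\]
by $|1-s_N|+|y_N-x_N|$ and pass to a further subsequence. We obtain $(k_0,k)\in\R^{1+d}\setminus\{0\}$ with $k_0v(x)+k\cdot\nabla v(x)=0$ for all $v\in Z$. This is impossible, because $x$ is an interior point of $\Omega$. So {\bf(A3)} holds for some $N_0$, and then for all $N\ge N_0$.
\end{proof}

\begin{remark}
The proof uses compactness and gives no explicit value of $\gamma$. The exact form of $\beta$ is needed only in the third step of the proof of Theorem~\ref{T:dense}. We do not know whether fewer than $d+1$ localized Brownian motions suffice.
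\end{remark}

\end{document}
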